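\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,booktabs,mathtools,amssymb,amsthm,enumitem}
\usepackage[ruled,vlined]{algorithm2e}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\epsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\Dtr}{\mathcal{D}^{\mathrm{train}}}
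\newcommand{\Dte}{\mathcal{D}^{\mathrm{test}}}
\newcommand{\fl}[1]{\|#1\|_{\flat}}
\newcommand{\fr}[1]{\|#1\|_{\mathrm{F}}}
\newcommand{\op}[1]{\|#1\|_{\mathrm{op}}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sqw}{sq}

\title{Learning Halfspaces under Every Log-Concave Distribution,\\ with and without Distribution Shift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Halfspaces can be learned to error $\opt+\eps$ in time $d^{\poly(1/\eps)}$ when the data are Gaussian, and they can be testably learned under distribution shift at a similar cost. For general log-concave data the best known running time has been $d^{2^{\poly(1/\eps)}}$, even with no shift. The known algorithms rest on polynomial approximation, which converges very slowly under exponential tails.

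We show that halfspaces can be agnostically learned to error $\opt+\eps$ under every log-concave distribution in time $d^{O(1/\eps^2)}+2^{\poly(1/\eps)}$. The exponent of $d$ matches the statistical query lower bound for the Gaussian. The algorithm is proper, does not know the distribution, and certifies its own answer with a single test that all log-concave distributions pass. It extends to arbitrary functions of $k$ halfspaces in time $d^{O(k^4/\eps^2)}+2^{\poly(k/\eps)}$. At the same cost we obtain testable learning with distribution shift, for an unknown log-concave training marginal and an arbitrary test distribution.

The main tool is an algorithmic regularity lemma. Every linear form splits into a head, which belongs to a list that we can compute, and a tail, which is nearly independent of the head and the label. We find the list by randomly contracting cumulant tensors. The recent proof of the Kannan--Lov\'asz--Simonovits conjecture is used only to show that the test accepts.
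\end{abstract}

\section{Introduction}

A classifier is often deployed on data that differ from its training data and come without labels. Klivans, Stavropoulos and Vasilyan \cite{KSV24} introduced \emph{testable learning with distribution shift} (TDS learning) to obtain guarantees in this situation. The learner may reject the test data, but if it accepts, its hypothesis must be accurate on them. Nothing is assumed about the test distribution. Under standard hardness assumptions, something must be assumed about the training distribution, even for halfspaces \cite{KPSV26}. It is natural to ask how little suffices.

The general method of \cite{KSV24} matches moments and uses sandwiching polynomials. For functions of $k$ halfspaces it runs in time $d^{\poly(k/\eps)}$ under the Gaussian, and more generally under anticoncentrated distributions whose tails are strictly lighter than exponential \cite{KSV26}. This leaves out the log-concave distributions, which are the standard nonparametric model of well-behaved data and include the uniform distribution on every convex body. Their tails can be exactly exponential, and then the sandwiching degree of one halfspace is $2^{\Omega(1/\eps)}$ (Proposition~\ref{prop:lower}).

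The obstacle is older than the model. Kalai, Klivans, Mansour and Servedio \cite{KKMS08} showed in 2005 that halfspaces can be agnostically learned in time $d^{\poly(1/\eps)}$ under the uniform distribution on the sphere or the cube. For log-concave distributions their exponent was a much larger function of $\eps$. The best bound for error $\opt+\eps$ has remained $d^{2^{\poly(1/\eps)}}$; see \cite{KKM13} and \cite[Table 1]{DKM26}.

We remove this obstacle. For halfspaces, every log-concave distribution admits the Gaussian exponent $O(1/\eps^2)$ in agnostic learning, in testable learning and in TDS learning.

\subsection{Our Results}

\paragraph{Learning Setup.}
For $F:\{\pm1\}^k\to\{\pm1\}$, let $\cC_F$ be the class of functions $F(h_1,\dots,h_k)$, where the $h_i$ are general halfspaces on $\R^d$ and $d\ge2$. Throughout, $\cC$ is either $\cC_F$ for a given $F$, or the union of $\cC_F$ over all $F$. Thus $\cC$ may be the class of halfspaces, of intersections of $k$ halfspaces, or of all functions of $k$ halfspaces. For a distribution or multiset $\cD$ of labeled points, put
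\[
\err(f;\cD)=\pr_{(x,y)\sim\cD}[f(x)\ne y],\qquad \opt(\cD)=\inf_{f\in\cC}\err(f;\cD).
\]
Labels are always arbitrary. A distribution is log-concave if it has a density $e^{-V}$ with $V:\R^d\to\R\cup\{\infty\}$ convex. It need not be isotropic or known to the learner.

\begin{theorem}[Agnostic and Testable Learning]\label{thm:agnostic}
There is an algorithm that draws samples from an arbitrary labeled distribution $\cD$, runs in time
\begin{equation}\label{eq:time}
\bigl(d^{O(k^4/\eps^2)}+2^{\poly(k/\eps)}\bigr)\cdot\poly(1/\delta),
\end{equation}
and either rejects or outputs $h\in\cC$. With probability at least $1-\delta$ the following hold.
\begin{enumerate}[label=\textnormal{(\alph*)},nosep]
\item \textnormal{(Soundness.)} If it outputs $h$, then $\err(h;\cD)\le\opt(\cD)+\eps$.
\item \textnormal{(Completeness.)} If the marginal of $\cD$ on $\R^d$ is log-concave, it does not reject.
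\end{enumerate}
\end{theorem}

This is a tester-learner in the sense of \cite{RV23}, and it is universal in the sense of \cite{GKSV23}. To our knowledge the running time is new even for $k=1$, for improper learning, and without the test.

\paragraph{Distribution Shift.}
A TDS learner sees labeled samples from $\Dtr$ and unlabeled samples from $\Dte$. Its benchmark is $\lambda=\inf_{f\in\cC}\{\err(f;\Dtr)+\err(f;\Dte)\}$, and error $\Omega(\lambda)$ is unavoidable \cite{KSV24}.

\begin{theorem}[TDS Learning]\label{thm:tds}
There is an algorithm with running time \eqref{eq:time} that either rejects or outputs $h\in\cC$. For all $\Dtr$ and $\Dte$, with probability at least $1-\delta$ the following hold.
\begin{enumerate}[label=\textnormal{(\alph*)},nosep]
\item \textnormal{(Soundness.)} If it outputs $h$, then $\err(h;\Dte)\le\lambda+\opt(\Dtr)+\eps\le2\lambda+\eps$.
\item \textnormal{(Completeness.)} If the two marginals on $\R^d$ are equal and log-concave, it does not reject.
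\end{enumerate}
\end{theorem}

\begin{table}[ht]
\centering\small
\begin{tabular}{cllll}
\toprule
&\textbf{Function class}&\textbf{Setting}&\textbf{Previous exponent}&\textbf{This work}\\ \midrule
1&Halfspaces&Agnostic, $\opt+\eps$&$2^{\poly(1/\eps)}$ \cite{KKMS08}&$O(1/\eps^2)$\\
2&Functions of $k$ halfspaces&Agnostic, $\opt+\eps$&$2^{\poly(k/\eps)}$ \cite{KKM13}&$O(k^4/\eps^2)$\\
3&Functions of $k$ halfspaces&Testable, $\opt+\eps$&at least that of line 2&$O(k^4/\eps^2)$\\
4&Functions of $k$ halfspaces&TDS, $O(\lambda)+\eps$&$2^{\Omega(1/\eps)}$, via sandwiching&$O(k^4/\eps^2)$\\
\bottomrule
\end{tabular}
\caption{The exponent of $d$ in the running time, for general log-concave marginals. The previous bounds in lines 1 and 2 are quoted as stated in \cite{DKM26}.}
\end{table}

We do not claim that the dependence on $k$ is optimal, and we have not optimized the term $2^{\poly(k/\eps)}$.

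\subsection{Techniques}

\paragraph{Heads and Tails.}
Suppose first that $x$ has independent two-sided exponential coordinates. A unit vector $u$ has at most $1/\eps^2$ coordinates larger than $\eps$. We can guess these at cost about $d^{1/\eps^2}$, and the other coordinates contribute an almost Gaussian term to $u\cdot x$. This split into a head and a tail is familiar from the hypercube \cite{Ser07}. A general log-concave distribution has no distinguished coordinates and no independence. We show that the split nevertheless exists, and can be found at the same cost.

\paragraph{Beyond Moment Matching.}
We use moments to \emph{locate} the non-Gaussian directions, and we make no polynomial approximation along them. These are the directions in which some cumulant tensor is large. Optimizing over a tensor is hard in general. However, a Poincar\'e inequality bounds every matrix flattening of every cumulant, independently of $d$. For tensors with this property, we show that a contraction with random Gaussian vectors has a noticeable chance of revealing part of any given large direction. A part of length $\alpha$ is found with probability about $d^{-\alpha^2/\eps^2}$. Squared lengths add up to at most one, which gives the exponent $O(1/\eps^2)$.

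\paragraph{Testing the Assumptions.}
The argument needs the Poincar\'e inequality only for low-degree polynomials, and only on the sample. This is an eigenvalue condition, so we can test it. The result is a certified solver for empirical risk minimization (ERM), from which both theorems follow.

\subsection{Related Work}

\paragraph{Agnostic Learning.}
Under log-concave marginals, error $O(\opt)+\eps$ is achievable in polynomial time for homogeneous halfspaces \cite{ABL17} and for general halfspaces \cite{Zhe26}. The closest work to ours is by Diakonikolas, Kane and Ma \cite{DKM26}. They obtain error $(1+c)\opt+\eps$ for functions of halfspaces, also testably when the marginal is known. Their exponent of $d$ is the sandwiching degree at accuracy $c$. Their algorithm is therefore faster than ours for constant $c$ and small $\eps$, but its exponent is at least exponential in $1/\eps$ for $c=\eps$. They too use Poincar\'e inequalities to bound label tensors, and spectral methods to reduce the dimension. Proper learners with error $\opt+\eps$ were known for the Gaussian \cite{DKK21,TV26}. From these we borrow the idea of replacing irrelevant directions by random thresholds.

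\paragraph{TDS Learning and Testable Learning.}
For isotropic log-concave training marginals, \cite{KSV24} TDS learn a single homogeneous halfspace. Sandwiching implies testable learning \cite{GKK23} and TDS learning \cite{KSV24,CKK24}. Limits of polynomial approximation under heavy tails are studied in \cite{BS15}. The universal tester-learner of \cite{GKSV23} has error $O(\opt)+\eps$ for homogeneous halfspaces. Our step from ERM to TDS learning is the classical method of measuring discrepancy by trying to classify training points against test points \cite{BBC10}; see \cite{BDF26,Sta26} for related connections.

\paragraph{Isoperimetry and Tensors.}
The Kannan--Lov\'asz--Simonovits (KLS) conjecture was proved by Bizeul, Klartag and Lehec \cite{BKL26}, using a criterion of Song and Zhang; see also \cite{BK26}. Cumulants and Appell polynomials are central to those proofs, and the one-index case of our Lemma~\ref{lem:cumulant} appears in \cite{BKL26} for log-concave measures. Iterated Poincar\'e inequalities were used to certify moment bounds in \cite{KS17}; see also \cite{Sto26}. Random contractions are a standard tool for tensor problems \cite{KN08,BKS15,MSS16}. Lemma~\ref{lem:chaos} is a variant of the iterated Khintchine inequality \cite{HP93}, proved with an ordering argument as in \cite{MS12}. The new ingredients are the two samplers of Section~\ref{sec:samplers} and the regularity lemma built from them.

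\section{Technical Overview}

\subsection{Certified Empirical Risk Minimization}

Theorems~\ref{thm:agnostic} and~\ref{thm:tds} follow from a statement about finite data sets, which we prove in Section~\ref{sec:learning}.

\begin{theorem}[Certified ERM]\label{thm:erm}
Given a multiset $S$ of $n$ labeled points in $\R^d$ and $\eps,\delta\in(0,1)$, Algorithm~\ref{alg:erm} runs in time $\poly(n)\,d^{O(k^4/\eps^2)}\,2^{\poly(k/\eps)}\log(2/\delta)$ and either rejects or outputs $h\in\cC$.
\begin{enumerate}[label=\textnormal{(\alph*)},nosep]
\item \textnormal{(Soundness.)} For every $S$, it outputs an $h$ with $\err(h;S)>\opt(S)+\eps$ with probability at most $\delta$.
\item \textnormal{(Completeness.)} Suppose the points are $n\ge d^{Ck^4/\eps^2}/\delta^2$ independent samples from a log-concave distribution, where $C$ is a large universal constant. Then, whatever the labels, it rejects with probability at most $\delta$.
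\end{enumerate}
\end{theorem}

\subsection{A Regularity Lemma for Linear Forms}

\begin{theorem}[Informal, see Theorem~\ref{thm:reg}]
Let $(x,y)$ be a labeled point whose marginal is isotropic and satisfies a low-degree Poincar\'e inequality. We can sample a vector $v$ such that, for every unit vector $u$, the following holds with probability $d^{-O(1/\eps^2)}2^{-\poly(1/\eps)}$. With $w=u-v$ and $x'$ an independent copy of $x$, the pairs $(u\cdot x,\,y)$ and $(v\cdot x+w\cdot x',\,y)$ look alike to all shifts of a given test function that is smooth at scale $\eps$.
\end{theorem}

\paragraph{Finding the head.}
We begin with $v=0$. Two things can prevent $w\cdot x$ from being replaced by an independent copy. One is a large higher cumulant of $w\cdot x$. The other is a correlation between a polynomial in $w\cdot x$ and a function of $(v\cdot x,y)$. In both cases a tensor that we can compute is large at the unknown vector $w$. We then sample a direction correlated with $w$ and move $v$ along it, which shortens $w$.

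\paragraph{Keeping the exponent small.}
Our first sampler finds such a direction with probability that is inverse quasi-polynomial in the Frobenius norm of the tensor. That norm can be of order $\sqrt d$ for a cumulant, so this sampler alone would give an exponent $\poly(1/\eps)$. Our second sampler finds a subspace of dimension $2^{\poly(1/\eps)}$ that contains a part of $w$, at a cost that depends on the length of that part. The first sampler is then needed only on tensors whose Frobenius norm does not grow with $d$.

\paragraph{Using the lemma.}
Fixing the best value of $w\cdot x'$ turns the optimal halfspace into an almost equally good halfspace with normal $\pm v$. Smoothing the halfspace is harmless if no thin slab contains many sample points. A second application of the lemma certifies this.

\subsection{Lower Bounds}

Already for the Gaussian, and for $d\ge\poly(1/\eps)$, a statistical query algorithm that agnostically learns halfspaces needs tolerance $d^{-\Omega(1/\eps^2)}$ or $2^{d^{\Omega(1)}}$ queries \cite{DKPZ21}. Theorem~\ref{thm:agnostic} matches this exponent for $k=1$. The next bound is a classical consequence of Gauss quadrature. We include it to show that sandwiching cannot give our results.

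\begin{proposition}\label{prop:lower}
Let $x$ have the isotropic log-concave density $\frac12\operatorname{sech}(\pi x/2)$ on $\R$. If polynomials satisfy $p_{\mathrm{down}}\le\sign\le p_{\mathrm{up}}$ and $\E[p_{\mathrm{up}}-p_{\mathrm{down}}]\le\eps\le1/2$, then one of them has degree $2^{\Omega(1/\eps)}$.
\end{proposition}

\begin{proof}
The orthonormal (Meixner--Pollaczek) polynomials satisfy $xP_n=(n+1)P_{n+1}+nP_{n-1}$. Hence $P_{2i+1}(0)=0$ and $P_{2i}(0)^2=\prod_{l\le i}(\frac{2l-1}{2l})^2\le\frac1{2i+1}$. The Gauss quadrature with $2n+1$ nodes has positive weights and is exact up to degree $4n+1$. It gives the node $0$ the weight $1/\sum_{i\le n}P_{2i}(0)^2\ge1/(1+\ln(2n+1))$. The polynomial $p_{\mathrm{up}}-p_{\mathrm{down}}$ is nonnegative, and by continuity it is at least $2$ at $0$. So degree at most $4n+1$ forces $\eps\ge2/(1+\ln(2n+1))$.
\end{proof}

\section{Notation and Basic Definitions}

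We write $\|\cdot\|$ for the Euclidean norm and $\Pi_E$ for the orthogonal projection onto a subspace $E$. The letter $C$ denotes universal constants. Running times are in the real arithmetic model, with Gaussian sampling and with eigendecompositions at polynomial cost.

\paragraph{Tensors.}
Let $T$ be a symmetric tensor of order $j$ on $\R^d$. We write $T(a_1,\dots,a_r)$ for the tensor of order $j-r$ obtained by contracting $T$ with the vectors $a_1,\dots,a_r$, and $T(a^r)$ when they all equal $a$. For $1\le r<j$, the \emph{$r$-th flattening} of $T$ is $T$ viewed as a $d^r\times d^{j-r}$ matrix. For $j\ge2$, let $\fl T$ be the largest operator norm of a flattening. Let $\fr T$ be the Frobenius norm. Considering the first flattening gives
\begin{equation}\label{eq:norms}
\fl T\le\fr T\le\sqrt d\,\fl T,\qquad \fr{T(a)}\le\fl T\,\|a\|.
\end{equation}
Projecting all indices onto a subspace $E$ gives a tensor $T|_E$, and increases neither norm.

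\begin{definition}[Low-Degree Poincar\'e Inequality]\label{def:poincare}
Let $\sigma\ge1$. A finitely supported distribution on $\R^d$ is \emph{$(\sigma,p)$-Poincar\'e} if it is isotropic (mean $0$, covariance $I$) and $\Var(Q)\le\sigma^2\,\E\|\nabla Q\|^2$ for every polynomial $Q$ of degree at most $p$.
\end{definition}

Both sides are quadratic forms in the coefficients of $Q$. For a support of size $n$, the condition can therefore be checked in time $\poly(n,d^p)$. We use the following known results.

\begin{fact}\label{fact:lc}
Let $x$ be isotropic and log-concave on $\R^d$, and let $Q$ be a polynomial of degree $p$.
\begin{enumerate}[label=\textnormal{(\roman*)},nosep]
\item \textnormal{(KLS, \cite[Theorem 1.1]{BKL26})} $\Var(Q)\le C_{\mathrm{KLS}}\,\E\|\nabla Q\|^2$ for a universal constant $C_{\mathrm{KLS}}\ge1$.
\item \textnormal{(\cite{CW01})} $(\E Q^4)^{1/4}\le C^p(\E Q^2)^{1/2}$.
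\item \textnormal{(\cite{LV07})} For a unit vector $u$, the density of $u\cdot x$ is unimodal and at most $1$.
\end{enumerate}
\end{fact}

\begin{fact}[Bernstein's inequality]
A trigonometric polynomial $f(a)=\sum_\xi c_\xi e^{\ii\xi a}$ with frequencies $\xi\in[-K,K]$ satisfies $\|f'\|_\infty\le K\|f\|_\infty$.
\end{fact}

\begin{fact}[Banach \cite{Ban38}]\label{fact:banach}
For a real symmetric tensor $R$ of order $b$ and unit vectors $a_1,\dots,a_b$, there is a unit vector $a$ with $|R(a^b)|\ge|R(a_1,\dots,a_b)|$.
\end{fact}

\section{Tensor Bounds from the Poincar\'e Inequality}\label{sec:cumulants}

In this section $x$ is $(\sigma,p)$-Poincar\'e. Define the symmetric \emph{cumulant tensors} $\kappa_j$ and \emph{Appell tensors} $A_b(x)$ by the expansions, near $\theta=0$,
\begin{equation}\label{eq:gen}
\Lambda(\theta):=\ln\E e^{\theta\cdot x}=\sum_{j\ge2}\kappa_j(\theta^j),\qquad
e^{\theta\cdot x-\Lambda(\theta)}=\sum_{b\ge0}\langle A_b(x),\theta^{\otimes b}\rangle.
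\end{equation}
The factorials are absorbed in the tensors, so $\kappa_2=I/2$. The entries of $A_b$ are polynomials of degree $b$. We have $A_0=1$ and $\E A_b=0$ for $b\ge1$. Differentiating \eqref{eq:gen} in $x$ gives $\partial_l\langle Y,A_b\rangle=\langle Y(e_l),A_{b-1}\rangle$ for every symmetric $Y$ of order $b$.

\begin{lemma}\label{lem:appell}
Let $b\ge1$, and let $q\ge2$ be a power of two with $bq\le2p$. For every tensor $Y$ of order $b$,
$\|\langle Y,A_b\rangle\|_{L^q}\le(\sigma(q-1))^b\fr Y$.
\end{lemma}

\begin{proof}
We first show that a vector-valued polynomial $Q$ with mean zero and degree at most $b$ satisfies
\begin{equation}\label{eq:Lq}
\|Q\|_{L^q}\le\sigma(q-1)\|\nabla Q\|_{L^q},
\end{equation}
where $\nabla Q$ carries the Frobenius norm. For $q=2$, sum the Poincar\'e inequality over coordinates. For $q=2r$ with $r\ge2$, apply it to the polynomial $\|Q\|^r$, of degree at most $p$, and use H\"older's inequality:
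\[
\|Q\|_{L^q}^q\le\|Q\|_{L^r}^q+\sigma^2r^2\|Q\|_{L^q}^{q-2}\|\nabla Q\|_{L^q}^2.
\]
One of the terms on the right is at least half of the left side. So $\|Q\|_{L^q}\le2\|Q\|_{L^r}$ or $\|Q\|_{L^q}\le\sqrt2\sigma r\|\nabla Q\|_{L^q}$. In both cases \eqref{eq:Lq} follows, in the first by induction.

We may assume that $Y$ is symmetric. The derivatives of $\langle Y,A_b\rangle$ of orders $0,\dots,b-1$ have mean zero, and its $b$-th derivative is $Y$. Apply \eqref{eq:Lq} $b$ times.
\end{proof}

\begin{lemma}[Flattenings of Cumulants]\label{lem:cumulant}
For $2\le j\le p$, the tensor $T_j:=\kappa_j/(2\sigma)^j$ has $\fl{T_j}\le1$.
\end{lemma}

\begin{proof}
Let $\Gamma_{ab}$ be the $d^a\times d^b$ matrix $\E[A_aA_b^\top]$. By Lemma~\ref{lem:appell} with $q=2$ and Cauchy--Schwarz, $\op{\Gamma_{ab}}\le\sigma^{a+b}$ for $a,b\le p$. Multiply two copies of the second expansion in \eqref{eq:gen}, take expectations, and take logarithms:
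\[
\Lambda(\theta+\theta')-\Lambda(\theta)-\Lambda(\theta')=\ln\Bigl(1+\sum_{a,b\ge1}\langle\theta^{\otimes a},\Gamma_{ab}\,\theta'^{\otimes b}\rangle\Bigr).
\]
Compare the terms of bidegree $(a,b)$, where $a,b\ge1$ and $a+b=j$. We get $\binom ja\kappa_j(\theta^a,\theta'^b)=\langle\theta^{\otimes a},M\theta'^{\otimes b}\rangle$ with
\[
M=\sum_{r\ge1}\frac{(-1)^{r-1}}r\sum_{\substack{a_1+\dots+a_r=a\\ b_1+\dots+b_r=b}}\Gamma_{a_1b_1}\otimes\dots\otimes\Gamma_{a_rb_r},
\]
where all $a_i,b_i\ge1$. There are at most $2^j$ terms, so $\op M\le(2\sigma)^j$. Tensor powers span the symmetric tensors. Hence the $a$-th flattening of $\binom ja\kappa_j$ is $M$ composed on both sides with the orthogonal projections onto symmetric tensors.
\end{proof}

\begin{lemma}\label{lem:label}
Let $k\le p$ and $1\le b\le p$. Let $r_\tau$, for $\tau\in\{\pm1\}^k$, be real random variables, jointly distributed with $x$, such that $\sum_\tau|r_\tau|\le1$. Then $\sum_\tau\fr{\E[r_\tau A_b]}\le(4\sigma k)^b$.
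\end{lemma}

\begin{proof}
Let $q$ be the least power of two that is at least $\max(2,k/b)$, and let $q'$ be its conjugate exponent. Then $q\le2k$ and $bq\le2p$. By duality and Lemma~\ref{lem:appell}, $\fr{\E[r_\tau A_b]}\le(2\sigma k)^b\|r_\tau\|_{L^{q'}}$. By H\"older's inequality, $\sum_\tau\|r_\tau\|_{L^{q'}}\le2^{k/q}(\E\sum_\tau|r_\tau|^{q'})^{1/q'}\le2^b$.
\end{proof}

\section{Sampling the Heavy Directions of a Tensor}\label{sec:samplers}

In this section $T$ is a symmetric tensor on $\R^d$ of order $j=m+2\ge3$, with $\fl T\le1$. A vector $w$ is \emph{$\rho$-heavy} for $T$ if $\|w\|\le1$ and $|T(w^j)|\ge\rho^m$. Both samplers below are given $T$ but not $w$, and run in time $\poly(d^j,1/\rho)$, where $\rho$ is the heaviness parameter. The vectors $g_1,g_2,\dots$ are independent standard Gaussians.

\subsection{Gaussian Contractions}

\begin{lemma}\label{lem:chaos}
For integers $1\le r\le j-2$ and $q\ge1$, we have $\pr\bigl[\fl{T(g_1,\dots,g_r)}>(10\sqrt q)^r\bigr]\le jd\cdot50^{-qr}$.
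\end{lemma}

\begin{proof}
Let $X$ be a flattening of $T(g_1,\dots,g_r)$. By Markov's inequality and a union bound, it suffices to show that $\E\tr(XX^\top)^q\le d\,(2q)^{qr}$.

Expand the trace and apply Wick's formula to each $g_l$. This gives $((2q-1)!!)^r\le(2q)^{qr}$ terms. Each term is a full contraction of $2q$ copies of $T$, in which every index is shared by two different copies. Number the copies in their order in the trace. Then consecutive copies share at least one index.

Let $Z_c$ be the tensor obtained from the first $c$ copies by summing over the indices that they share among themselves. By \eqref{eq:norms}, $\fr{Z_1}\le\sqrt d$. For $1<c<2q$, copy $c$ shares some indices with earlier copies and the rest with later copies, and both groups are nonempty. So $Z_c$ arises from $Z_{c-1}$ by applying a flattening of $T$ tensored with an identity, and $\fr{Z_c}\le\fr{Z_{c-1}}$. The term equals $\langle Z_{2q-1},T\rangle$, which is at most $d$ in absolute value.
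\end{proof}

\begin{lemma}[Planting]\label{lem:plant}
Fix $a\in\R^d$ and put $\theta_l=g_l+a$ for $l\le m$.
\begin{enumerate}[label=\textnormal{(\roman*)},nosep]
\item For every measurable set $\mathcal E$, $\pr[(g_l)_{l\le m}\in\mathcal E]\ge e^{-m\|a\|^2}\,\pr[(\theta_l)_{l\le m}\in\mathcal E]^2$.
\item For every seminorm $N$ on matrices, $N(T(\theta_1,\dots,\theta_m))\ge N(T(a^m))$ with probability at least $2^{-m}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is Cauchy--Schwarz, since the likelihood ratio has second moment $e^{m\|a\|^2}$. For (ii), the $2^m$ matrices $T(a\pm g_1,\dots,a\pm g_m)$ have the same distribution. Their average is $T(a^m)$, so one of them has seminorm at least $N(T(a^m))$.
\end{proof}

\subsection{Finding a Direction}

\begin{proposition}\label{prop:direction}
For $\zeta\in(0,1)$ there is a sampler $\textnormal{\textsc{Direction}}(T,\zeta)$ that outputs a vector $v$ with $\|v\|\le1$ and has the following property. If $\fr T\le B$ with $B\ge2$, then for every $\zeta$-heavy $w$,
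\[
\pr[v\cdot w\ge\zeta/4]\ge2^{-\poly(j,\,\log B,\,1/\zeta)}.
\]
\end{proposition}

\begin{proof}
Let $\nu=\zeta^m/(2j)$. Let $E$ be the span of the eigenvectors of the quadratic form $z\mapsto\fr{T(z)}^2$ with eigenvalue above $\nu^2$. The form has trace $\fr T^2$, so $D:=\dim E\le B^2/\nu^2$. Put $\bar w=\Pi_Ew$. Replacing $w$ by $\bar w$ in one argument at a time gives
\[
|T(\bar w^j)|\ge\zeta^m-j\nu\ge(\zeta/2)^m.
\]
The rest of the proof takes place in $E$. The output will lie in $E$, so $v\cdot w=v\cdot\bar w$.

\emph{The sampler.} Draw standard Gaussians $\theta_1,\dots,\theta_m\in E$. Put $S_0=T|_E$ and $S_i=S_{i-1}(\theta_i)$. Pick $i\in[m]$ uniformly, and output $0$ if $S_i=0$. Otherwise take a top singular pair of a flattening that attains $\fl{S_i}$. It defines a linear functional $Y$ on symmetric tensors with $Y(S_i)=\fl{S_i}$ and $|Y(\cdot)|\le\fl{\cdot}$. Output the vector $v_i$ defined by $v_i\cdot z=Y(S_{i-1}(z))/\fl{S_{i-1}}$. Then, by \eqref{eq:norms},
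\begin{equation}\label{eq:witness}
v_i\cdot\theta_i=\frac{\fl{S_i}}{\fl{S_{i-1}}},\qquad |v_i\cdot z|\le\frac{\fl{S_{i-1}(z)}}{\fl{S_{i-1}}}\le\|z\|.
\end{equation}

\emph{Analysis.} Let $q=j+\lceil\ln D\rceil$ and $L=40\sqrt q/\zeta$. Suppose first that the sampler uses the planted vectors $\theta_i=g_i+L\bar w$. By Lemma~\ref{lem:plant}(ii), $\fl{S_m}\ge(L\zeta/2)^m$ with probability at least $2^{-m}$. The tensor $S_{i-1}$ has order at least $3$ and is independent of $g_i$. So Lemma~\ref{lem:chaos} with $r=1$ shows that
\[
\fl{S_{i-1}(g_i)}\le(L\zeta/4)\fl{S_{i-1}}\quad\text{for all }i\le m,
\]
except with probability $j^2D\,50^{-q}\le2^{-m-1}$. Suppose that both events hold. Since $\fl{S_0}\le1$, some $i$ has $\fl{S_i}\ge(L\zeta/2)\fl{S_{i-1}}$. For this $i$, \eqref{eq:witness} gives
\[
L\,v_i\cdot\bar w=v_i\cdot\theta_i-v_i\cdot g_i\ge L\zeta/4.
\]
By Lemma~\ref{lem:plant}(i), the actual sampler succeeds with probability at least $m^{-1}4^{-m-1}e^{-mL^2}$.
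\end{proof}

\subsection{Finding a Subspace}

A \emph{random seed} is a uniformly random member of an orthonormal eigenbasis of the symmetric matrix $T(g_1,\dots,g_m)$.

\begin{lemma}\label{lem:seed}
Let $\varrho\in(0,1)$, $\|a\|\le1$ and $\|z\|=1$, and suppose that $\|T(a^m)z\|\ge\varrho^m$. Then $\|a\|\ge\varrho$, and a random seed $s$ satisfies
\[
\pr\bigl[\,|s\cdot z|\ge(\varrho/16)^m\bigr]\ge\exp\bigl(-C(j+\ln d)\|a\|^2/\varrho^2\bigr).
\]
\end{lemma}

\begin{proof}
The first claim holds because $\op{T(a^m)}\le\|a\|^m$. Put $q=1+\lceil(\ln d)/m\rceil$, $\omega=10\sqrt q$ and $L=4\omega/\varrho$. Write
\[
H=T(g_1+La,\dots,g_m+La)=H_0+H_1,\qquad H_0=T(g_1,\dots,g_m).
\]
Consider three events.
\begin{itemize}[nosep]
\item $\op{H_0}\le\omega^m$. By Lemma~\ref{lem:chaos}, this fails with probability at most $j\,50^{-m}\le8^{-m}$.
\item $\fr{H_1}\le(4L)^m$. The multilinear expansion of $H_1$ has one term for each nonempty set $J\subseteq[m]$ of arguments that take $La$. These terms are uncorrelated, so \eqref{eq:norms} gives $\E\fr{H_1}^2=\sum_JL^{2|J|}\fr{T(a^{|J|})}^2\le(2L^2)^m$. The event fails with probability at most $8^{-m}$.
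\item $\|Hz\|\ge(L\varrho)^m\ge4\omega^m$. By Lemma~\ref{lem:plant}(ii), this holds with probability at least $2^{-m}$.
\end{itemize}
All three hold with probability at least $4^{-m}$. Suppose they do. A unit eigenvector $s$ of $H$ with eigenvalue $|\lambda_s|>2\omega^m$ has $\|H_1s\|\ge|\lambda_s|/2$. So the squares of these eigenvalues sum to at most $4\fr{H_1}^2$. Expanding $z$ in the eigenbasis,
\[
16\,\omega^{2m}\le\|Hz\|^2\le4\,\omega^{2m}+4(4L)^{2m}\max_s(s\cdot z)^2.
\]
Thus some basis vector has $|s\cdot z|\ge(\omega/4L)^m=(\varrho/16)^m$. By Lemma~\ref{lem:plant}(i), a random seed has this property with probability at least $d^{-1}16^{-m}\exp(-mL^2\|a\|^2)$. Finally, $mL^2=O((j+\ln d)/\varrho^2)$ and $\|a\|\ge\varrho$.
\end{proof}

The lemma charges us for $\|a\|^2$, but it returns only a tiny overlap. We now grow the seed into a subspace that captures as much of $w$ as we were charged for.

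\begin{proposition}\label{prop:subspace}
For $\rho\in(0,1)$ there is a sampler $\textnormal{\textsc{Subspace}}(T,\rho)$ that outputs a subspace $E$ of dimension at most $2^{\poly(j,\,\log(2/\rho))}$ and has the following property. For every $\rho$-heavy $w$ there is $\alpha\ge\rho/4$ such that
\[
\pr\bigl[\,\|\Pi_Ew\|\ge\alpha\bigr]\ge\exp\bigl(-C(j+\ln d)\,\alpha^2/\rho^2\bigr).
\]
\end{proposition}

\begin{proof}
Set
\[
\ell=\lceil\log_2(4/\rho)\rceil,\qquad\gamma=(\rho/64)^m,\qquad R=\lceil\ell\log_2(1/\gamma)\rceil,\qquad\nu=\frac{(\rho^m/2)^{R+1}}{4R+2m}.
\]

\emph{The sampler.} For a subspace $E$ with orthonormal basis $(e_i)$, consider the quadratic form $z\mapsto\sum_i\fr{T(e_i,z)}^2$. By \eqref{eq:norms}, its trace is at most $\dim E$. Let $N(E)$ be the span of $E$ and of the eigenvectors of this form with eigenvalue above $\nu^2$. Then $\dim N(E)\le(1+\nu^{-2})\dim E$, and by Cauchy--Schwarz
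\begin{equation}\label{eq:local}
\fr{T(e,z)}\le\nu\|e\|\|z\|\qquad\text{for all }e\in E\text{ and }z\perp N(E).
\end{equation}
For a unit vector $s$, let $E_0(s)=\operatorname{span}(s)$ and $E_{i+1}(s)=N(E_i(s))$. The sampler outputs $E_{R+1}(s)$ for a random seed $s$. The dimension is at most $(1+\nu^{-2})^{R+1}$, as claimed.

\emph{Localization.} Let $M=T(w^m)$ and $\lambda_1=\op M\in[\rho^m,1]$. For $0\le l\le\ell$ define
\[
Z_l=\{s:\ \|s\|=1,\ \|M^Rs\|\ge\gamma^l\lambda_1^R\}.
\]
These sets increase with $l$, and $Z_0$ contains a top eigenvector of $M$. For $s\in Z_\ell$ put $a(s)=\Pi_{E_{R+1}(s)}w$ and $z(s)=M^Rs/\|M^Rs\|$. We claim that
\begin{equation}\label{eq:localized}
\|T(a(s)^m)\,z(s)\|\ge\lambda_1/4\ge(\rho/4)^m.
\end{equation}
By the choice of $R$, we have $\|M^Rs\|\ge(\lambda_1/2)^R$. The ratios $\|M^{i+1}s\|/\|M^is\|$ are nondecreasing in $i$, by Cauchy--Schwarz. Hence $\|Mz(s)\|\ge\lambda_1/2$.

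By \eqref{eq:local}, $M$ maps the unit ball of $E_i(s)$ to within distance $\nu$ of $E_{i+1}(s)$. By induction, $M^Rs$ is within distance $R\nu$ of its projection $e$ onto $E_R(s)$. Now replace $w$ by $a(s)$ in one argument at a time. Since $w-a(s)\perp N(E_R(s))$, \eqref{eq:local} gives $\|(M-T(a(s)^m))e\|\le m\nu$. Therefore
\[
\|(M-T(a(s)^m))M^Rs\|\le(2R+m)\nu\le\tfrac12(\lambda_1/2)^{R+1}\le\tfrac{\lambda_1}4\|M^Rs\|,
\]
which proves \eqref{eq:localized}.

\emph{Choosing the scale.} Let $\alpha_l=\inf_{s\in Z_l}\|a(s)\|$. By \eqref{eq:localized} and the first claim of Lemma~\ref{lem:seed},
\[
1\ge\alpha_0\ge\dots\ge\alpha_\ell\ge\rho/4\ge2^{-\ell}.
\]
So some $l<\ell$ has $\alpha_{l+1}\ge\alpha_l/2$. Put $\alpha=\alpha_{l+1}$, and choose $s_0\in Z_l$ with $\|a(s_0)\|\le2\alpha_l\le4\alpha$. Apply Lemma~\ref{lem:seed} with $a(s_0)$, $z(s_0)$ and $\varrho=\rho/4$. With the probability claimed in the proposition, the seed satisfies $|s\cdot z(s_0)|\ge\gamma$. In that case, since $M$ is symmetric,
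\[
\|M^Rs\|\ge|s_0\cdot M^Rs|=|s\cdot M^Rs_0|\ge\gamma\|M^Rs_0\|.
\]
Thus $s\in Z_{l+1}$, and so $\|a(s)\|\ge\alpha$.
\end{proof}

\section{The Regularity Lemma}\label{sec:reg}

Let $K,P\ge1$. Let $\psi:\R\to[0,1]$ be a trigonometric polynomial with period $P$ and frequencies in $[-K,K]$. Put $\psi_{+1}=\psi$ and $\psi_{-1}=1-\psi$. For $\tau\in\{\pm1\}^k$, $F:\{\pm1\}^k\to[-1,1]$ and $a\in\R^k$, define
\[
\varphi_\tau(a)=\prod_{i=1}^k\psi_{\tau_i}(a_i),\qquad\varphi_F=\sum_\tau F(\tau)\varphi_\tau.
\]
Then $|\varphi_F|\le1$. Bernstein's inequality for $\psi-\frac12$ gives $|\psi^{(r)}|\le K^r/2$ for $r\ge1$. Hence, for a tuple $I=(i_1,\dots,i_b)\in[k]^b$ and $\partial_I=\partial_{i_1}\cdots\partial_{i_b}$,
\begin{equation}\label{eq:deriv}
\sum_\tau|\partial_I\varphi_\tau|\le K^b.
\end{equation}

\begin{theorem}[Regularity Lemma]\label{thm:reg}
Let $\eta\in(0,1)$, and let $p\ge5k^2K^2+k\log_2(2KP)+\log_2(36/\eta)$ be even. Let $(x,y)$ be uniform on $n$ labeled points, with $x$ being $(\sigma,p)$-Poincar\'e. Algorithm~\ref{alg:walk} runs in time $\poly(n,d^p)\,2^{\poly(\sigma p/\eta)}$ and outputs $V\in\R^{d\times k}$. For every $U\in\R^{d\times k}$ with unit columns, with probability at least
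\[
\pi_*=d^{-C\sigma^6k^2K^2}\,2^{-\poly(\sigma p/\eta)},
\]
the columns of $W=U-V$ have norm at most $1$ and the following hold.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item Let $x'$ be a copy of $x$ that is independent of $(x,y)$. For all $F$ and all $s\in\R^k$,
\[
\bigl|\E[y\,\varphi_F(U^\top x+s)]-\E[y\,\varphi_F(V^\top x+W^\top x'+s)]\bigr|\le\eta.
\]
\item For all $\xi\in[-K,K]^k$, we have $|\E e^{\ii(W\xi)\cdot x}|\le\exp\bigl(-\|W\xi\|^2/2+k\|\xi\|^2/16\bigr)+\eta$.
\end{enumerate}
\end{theorem}

The algorithm uses the tensors $T_j$ of Lemma~\ref{lem:cumulant}. It also uses the \emph{label tensors} of the current matrix $V$, which for $I\in[k]^b$ are
\[
R_{\tau,I,s}=\E\bigl[y\,(\partial_I\varphi_\tau)(V^\top x+s)\,A_b(x)\bigr].
\]
Its parameters are
\[
\rho=\frac1{512\,\sigma^3kK},\qquad\zeta_0=\frac\eta{32\,\sigma k^3K},\qquad\zeta=\min\{\rho/2,\ \zeta_0^3\},\qquad N=\lceil20k/\zeta^2\rceil+1.
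\]

\begin{algorithm}[ht]
\caption{Sampling a Head}\label{alg:walk}
\KwIn{The labeled points, $\psi$, and parameters $k,K,P,\eta,\sigma,p$}
Set $V=0$ and $\cS=\{0\}$. For at most $N$ rounds, make one of the four moves below, chosen uniformly. All other choices are also uniform. Then output $V$.\\[2pt]
\textbf{Stop.} End the loop.\\
\textbf{Grow.} Pick $j\in\{3,\dots,p\}$ and replace $\cS$ by $\cS+\textsc{Subspace}(T_j,\rho)$.\\
\textbf{Cumulant step.} Pick $j\in\{3,\dots,p\}$ and step along $T=\frac12(T_j-T_j|_{\cS^\perp})$.\\
\textbf{Label step.} Pick $b\in[p]$, $s\in[0,P)^k$, $\tau\in\{\pm1\}^k$ and $I\in[k]^b$. If $R=R_{\tau,I,s}$ is nonzero, step along the symmetrization $T$ of $R^{\otimes3}/\fr R^3$.\\[2pt]
To \emph{step along} $T$: draw $v=\textsc{Direction}(T,\zeta)$, add $\pm(\zeta/4)v$ with a random sign to a random column of $V$, and replace $\cS$ by $\cS+\operatorname{span}(v)$.
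\end{algorithm}

Fix $U$, and let $W_1,\dots,W_k$ be the columns of $W=U-V$. Put
\[
c_{b,\tau}(s)=\sum_{I\in[k]^b}R_{\tau,I,s}(W_{i_1},\dots,W_{i_b}).
\]
Call $V$ \emph{regular} if all $\|W_i\|\le1$ and the following two conditions hold.
\begin{enumerate}[label=(R\arabic*),nosep]
\item $|T_j((W\xi)^j)|\le(2\rho)^{j-2}$ whenever $3\le j\le p$ and $\|\xi\|\le k^{-1/2}$.
\item $\sum_\tau|c_{b,\tau}(s)|\le(\eta/4)^b$ whenever $1\le b\le p$ and $s\in\R^k$.
\end{enumerate}
All tensors have order at most $3p$, which gives the running time. The rest of Theorem~\ref{thm:reg} is the content of the next two lemmas.

\subsection{Reaching a Regular Matrix}

\begin{lemma}
The output of Algorithm~\ref{alg:walk} is regular with probability at least $\pi_*$.
\end{lemma}

\begin{proof}
At all times the columns of $V$ lie in $\cS$, and $\dim\cS\le2^{\poly(\sigma p/\eta)}$. The potential $\Phi=\fr{\Pi_{\cS^\perp}U}^2/k$ starts at $1$ and never increases.

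Consider a state in which all $\|W_i\|\le1$. Then $\|\xi\|\le k^{-1/2}$ implies $\|\xi\|_1\le1$ and $\|W\xi\|\le1$. We will specify a number $\Delta\ge0$ and an event in the next round, called \emph{success}. Success will keep all $\|W_i\|\le1$, lower $\Phi$ by at least $\Delta$, and have probability at least $\pi_0e^{-A\Delta}$, where
\[
\pi_0=2^{-\poly(\sigma p/\eta)},\qquad A=C(p+\ln d)/\rho^2.
\]
We take $\Delta=0$ except in Case 1. If $V$ is regular, success means stopping. Otherwise one of the following cases applies, and we use the first that does.

\paragraph{Case 1.} \emph{(R1) fails at $j$ and $w=W\xi$, and $w_\perp=\Pi_{\cS^\perp}w$ is $\rho$-heavy for $T_j$.}
Let $\alpha\ge\rho/4$ be given by Proposition~\ref{prop:subspace} for $w_\perp$, and set $\Delta=\alpha^2$. Success means that we grow with this $j$, and that the new subspace $\cS'$ has $\|\Pi_{\cS'}w_\perp\|\ge\alpha$. This has the required probability. The columns of $V$ lie in $\cS$, so $\Pi_{\cS'}w_\perp=(\Pi_{\cS'}-\Pi_\cS)U\xi$. Hence $\fr{(\Pi_{\cS'}-\Pi_\cS)U}^2\ge k\alpha^2$, and $\Phi$ falls by at least $\alpha^2$.

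\paragraph{Case 2.} \emph{(R1) fails at $j$ and $w=W\xi$, and $w_\perp$ is not $\rho$-heavy.}
The tensor $T$ of the cumulant step has $\fl T\le1$ and
\[
|T(w^j)|\ge\tfrac12\bigl((2\rho)^{j-2}-\rho^{j-2}\bigr)\ge\zeta^{j-2}.
\]
In an orthonormal basis adapted to $\cS$, the tensor $2T$ consists of the entries of $T_j$ that have an index in $\cS$. Each slice $T_j(e)$ has Frobenius norm at most $1$, so $\fr T^2\le j\dim\cS$.

\paragraph{Case 3.} \emph{(R2) fails at $b$.}
Let $s_0$ maximize $\sum_\tau|c_{b,\tau}(s)|$. Choose signs so that $c=\sum_\tau\pm c_{b,\tau}$ has $c(s_0)=\|c\|_\infty>(\eta/4)^b$. The function $c$ is a trigonometric polynomial with frequencies in $[-K,K]^k$. By Bernstein's inequality, $c(s)\ge c(s_0)/2$ whenever $\|s-s_0\|_\infty\le1/(2kK)$ modulo $P$. A uniform $s$ has this property with probability $(kKP)^{-k}$.

Fix such an $s$. By \eqref{eq:deriv} and Lemma~\ref{lem:label}, $\sum_{\tau,I}\fr{R_{\tau,I,s}}\le(4\sigma k^2K)^b$. So some nonzero $R=R_{\tau,I,s}$ satisfies
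\[
|R(W_{i_1},\dots,W_{i_b})|\ge\Bigl(\frac\eta{32\,\sigma k^2K}\Bigr)^b\fr R.
\]
Apply Fact~\ref{fact:banach} to the tensor $(\xi_1,\dots,\xi_b)\mapsto R(W\xi_1,\dots,W\xi_b)$ on $\R^k$, and rescale. We get $w=W\xi$ with $\|\xi\|=k^{-1/2}$ and $|R(w^b)|\ge\zeta_0^b\fr R$. The tensor $T$ of the label step then has $\fl T\le\fr T\le1$ and $|T(w^{3b})|\ge\zeta_0^{3b}\ge\zeta^{3b-2}$.

\paragraph{Progress in Cases 2 and 3.}
With probability $2^{-\poly(p)}$, the algorithm steps along a tensor for which some $W\xi$ with $\|\xi\|_1\le1$ is $\zeta$-heavy. This tensor has Frobenius norm at most $2^{\poly(\sigma p/\eta)}$. By Proposition~\ref{prop:direction}, we then have $v\cdot W\xi\ge\zeta/4$ with probability $2^{-\poly(\sigma p/\eta)}$. In that case $|v\cdot W_i|\ge\zeta/4$ for some $i$. Success means that all this happens and that the algorithm picks this column and the matching sign. Then $\|W_i\|^2$ falls by at least $\zeta^2/16$.

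\paragraph{Conclusion.}
Along a run of successes, Case 1 occurs at most $16/\rho^2\le4/\zeta^2$ times, and Cases 2 and 3 occur at most $16k/\zeta^2$ times in total. So such a run stops at a regular $V$ within $N$ rounds. By backward induction on $t$, after $t$ successes the probability that all remaining rounds succeed is at least $\pi_0^{N-t}e^{-A\Phi}$. For $t=0$ this is $\pi_0^Ne^{-A}\ge\pi_*$.
\end{proof}

\subsection{Regularity Implies Independence}

\begin{lemma}
If $V$ is regular, then \textnormal{(a)} and \textnormal{(b)} of Theorem~\ref{thm:reg} hold.
\end{lemma}

\begin{proof}
Put $\eps_0=e^{3k^2K^2}2^{-p}$. The choice of $p$ gives $18(2KP)^k\eps_0\le\eta/2$.

\emph{One frequency.} Fix $\xi\in[-K,K]^k$, so that $\sqrt k\|\xi\|\le kK$. Let $z=(W\xi)\cdot x$ and $\Lambda_\xi(t)=\sum_{j=2}^p\kappa_j((W\xi)^j)\,t^j$. For $3\le j\le p$, (R1) gives
\[
|\kappa_j((W\xi)^j)|\le(2\sigma\sqrt k\|\xi\|)^j(2\rho)^{j-2}\le4\sigma^2k\|\xi\|^2(128\sigma^2)^{-(j-2)}.
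\]
Summing over $j$, for complex $t$ with $|t|\le2$ we obtain
\begin{equation}\label{eq:Lambda}
\bigl|\Lambda_\xi(t)-t^2\|W\xi\|^2/2\bigr|\le k\|\xi\|^2|t|^3/16,\qquad|\Lambda_\xi(t)|\le3k^2K^2.
\end{equation}

Let $r$ be a complex function of $(x,y)$ with $|r|\le1$. Put $\gamma_b=\E[r\,\langle A_b(x),(W\xi)^{\otimes b}\rangle]$, and suppose that $|\gamma_b|\le4^{-b}$ for $0\le b\le p$. By \eqref{eq:gen}, the function $t\mapsto\E[re^{tz}]$ has the same Taylor coefficients up to order $p$ as the entire function
\[
G(t)=e^{\Lambda_\xi(t)}\sum_{b=0}^p\gamma_bt^b.
\]
On the circle $|t|=2$ we have $|G|\le2e^{3k^2K^2}$. By Cauchy's estimate, the coefficient of $t^l$ in $G$ is at most $2e^{3k^2K^2}2^{-l}$ in absolute value. So the terms of order at least $p$ contribute at most $4\eps_0$ to $G(\ii)$.

The choice $r=1$ is allowed, since then $\gamma_b=0$ for $b\ge1$. Its coefficient of order $p$ gives $\E z^p/p!\le2\eps_0$. As $p$ is even, $|e^{\ii z}-\sum_{l<p}(\ii z)^l/l!|\le z^p/p!$. Therefore $|\E[re^{\ii z}]-G(\ii)|\le6\eps_0$ for every allowed $r$. For $r=1$ this reads $|\E e^{\ii z}-e^{\Lambda_\xi(\ii)}|\le6\eps_0$, which together with \eqref{eq:Lambda} proves (b). Combining the two bounds,
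\begin{equation}\label{eq:decouple}
\Bigl|\E[re^{\ii z}]-\E[e^{\ii z}]\sum_{b=0}^p\ii^b\gamma_b\Bigr|\le18\eps_0.
\end{equation}

\emph{All frequencies.} Write $\varphi_F(a)=\sum_\xi\widehat\varphi(\xi)e^{\ii\xi\cdot a}$. There are at most $(2KP)^k$ frequencies, all in $[-K,K]^k$, and $|\widehat\varphi(\xi)|\le1$. Let $\gamma_b(\xi)$ be the numbers above for $r=\widehat\varphi(\xi)\,y\,e^{\ii\xi\cdot V^\top x}$. By the definition of the label tensors,
\[
c_b(s):=\sum_\tau F(\tau)c_{b,\tau}(s)=\sum_\xi\ii^b\gamma_b(\xi)e^{\ii\xi\cdot s},\qquad c_0(s)=\E[y\,\varphi_F(V^\top x+s)].
\]
For $1\le b\le p$, (R2) gives $\|c_b\|_\infty\le(\eta/4)^b$. The Fourier coefficients of $c_b$ obey the same bound, so $|\gamma_b(\xi)|\le4^{-b}$ and \eqref{eq:decouple} applies. Multiply it by $e^{\ii\xi\cdot s}$ and sum over $\xi$:
\[
\Bigl|\E[y\,\varphi_F(U^\top x+s)]-\sum_{b=0}^p\E\,c_b(s+W^\top x')\Bigr|\le\eta/2.
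\]
The terms with $b\ge1$ total at most $\sum_{b\ge1}(\eta/4)^b\le\eta/2$. This proves (a).
\end{proof}

\section{The Learning Algorithms}\label{sec:learning}

\subsection{Certified ERM}

Set $K=\lceil Ck/\eps\rceil$ for a large constant $C$, and set $p=10k^2K^2$, $\eta=1/K$ and $\sigma^2=8C_{\mathrm{KLS}}$. We use two trigonometric polynomials with values in $[0,1]$ and frequencies in $[-K,K]$.

The first is the normalized Fej\'er kernel, with period $2\pi$:
\[
\psi^{\mathrm{slab}}(a)=\frac1K\sum_{|l|<K}\Bigl(1-\frac{|l|}K\Bigr)e^{\ii la}=\Bigl(\frac{\sin(Ka/2)}{K\sin(a/2)}\Bigr)^2.
\]
It is at least $1/2$ on $[-1/K,1/K]$, and its integral over a period is $2\pi/K$.

The second is a smoothed square wave, with period $P=K$. Let $\sqw$ be the $P$-periodic function that equals $\sign$ on $[-P/2,P/2)$. Let $Z\in[-P/2,P/2]$ have the Jackson density, proportional to $(\sin(l\pi a/P)/\sin(\pi a/P))^4$ with $l=\lfloor KP/(4\pi)\rfloor$. This density has frequencies in $[-K,K]$, and the standard estimate for it is $\E|Z|=O(P/l)=O(1/K)$. Define $\psi^{\mathrm{step}}(a)=\pr[\sqw(a+Z)=1]$. For this choice of $\psi$, and independent copies $Z_i$ of $Z$,
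\begin{equation}\label{eq:mixture}
\varphi_F(a)=\E\,F\bigl(\sqw(a_1+Z_1),\dots,\sqw(a_k+Z_k)\bigr).
\end{equation}

For a vector $v$, the halfspaces with normal $v$ are nested. So we can choose $O(K)$ of them such that every other one agrees with a chosen one on all but a $1/K$ fraction of $S$. Let $\mathcal H(v)$ consist of these halfspaces for $v$ and for $-v$, together with the two constants.

\begin{algorithm}[ht]
\caption{Certified ERM}\label{alg:erm}
\KwIn{A labeled multiset $S$, and $\eps,\delta\in(0,1)$}
1. \textbf{Reject} if the points have singular covariance. Otherwise make them isotropic by an affine map.\\
2. \textbf{Reject} if the points are not $(\sigma,p)$-Poincar\'e.\\
3. Form a list $\cL_1$ from $\lceil\ln(2/\delta)/\pi_*\rceil$ runs of Algorithm~\ref{alg:walk} with $\psi^{\mathrm{slab}}$, one column, and all labels set to $1$.\\
4. \textbf{Reject} if $\E_S\,\psi^{\mathrm{slab}}(v\cdot x+s)>50/K$ for some $v\in\cL_1$ with $\frac12\le\|v\|\le2$ and some $s\in\{0,\frac1K,\frac2K,\dots,7\}$.\\
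5. Form a list $\cL_2$ from $\lceil\ln(2/\delta)/\pi_*\rceil$ runs of Algorithm~\ref{alg:walk} with $\psi^{\mathrm{step}}$, $k$ columns, and the true labels.\\
6. Among the functions $F(h_1,\dots,h_k)\in\cC$ with $V\in\cL_2$ and $h_i\in\mathcal H(V_i)$, \textbf{output} one with the least error on $S$, in the original coordinates.
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:erm}]
If $F$ is not fixed, the best $F$ for given $h_1,\dots,h_k$ takes the majority label on each cell. So Step 6 examines $O(K)^k$ candidates for each $V$. The running time follows from Theorem~\ref{thm:reg}, as $k^2K^2=O(k^4/\eps^2)$.

\paragraph{Soundness.}
Fix an $S$ that passes Steps 1 and 2, and let $(x,y)$ be uniform on the transformed points. Fix a unit vector $u$ and a number $t$ that maximize $\pr[|u\cdot x+t|\le1/K]$. Fix an $f\in\cC$ with the least error on $S$. On $S$ we can write $f=F(\sign(U_1\cdot x+s_1),\dots,\sign(U_k\cdot x+s_k))$ with unit vectors $U_i$. With probability at least $1-\delta$, there are $v\in\cL_1$ and $V\in\cL_2$ that satisfy the conclusions of Theorem~\ref{thm:reg} for $u$ and $U$ respectively. Suppose that this happens and that Step 4 does not reject.

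\emph{Slabs are light.} Let $w=u-v$, and note that $\|v\|\le2$. Part (a) of Theorem~\ref{thm:reg}, applied to the indicator of $\tau=+1$, gives
\[
\tfrac12\pr[|u\cdot x+t|\le1/K]\le\E\,\psi^{\mathrm{slab}}(v\cdot x+w\cdot x'+t)+1/K.
\]
If $\|v\|\ge1/2$, then Step 4 and Bernstein's inequality give $\E\,\psi^{\mathrm{slab}}(v\cdot x+s)\le100/K$ for every real $s$. So the right side is $O(1/K)$. Otherwise $\|w\|\ge1/2$, and by part (b) the expectation on the right is at most
\[
\frac1K\sum_{|l|<K}|\E e^{\ii l\,w\cdot x}|\le\frac1K\sum_{|l|<K}\Bigl(e^{-l^2/16}+\frac1K\Bigr)=O(1/K).
\]
We chose the heaviest slab of this width, and wider slabs can be covered by such slabs. Hence, for every unit vector $u'$, every $t'$ and every $r\ge0$,
\begin{equation}\label{eq:slab}
\pr[|u'\cdot x+t'|\le r]=O(r+1/K).
\end{equation}

\emph{Smoothing.} Clip each $s_i$ to $[-P/8,P/8]$. By Chebyshev's inequality, this changes $f$ on an $O(k/P^2)$ fraction of $S$. If $\sqw(a+Z)\ne\sign(a)$, then $|a|\le|Z|$ or $|a|\ge P/4$. For $a=U_i\cdot x+s_i$ these events have probability $O(1/K)$, by \eqref{eq:slab} and Chebyshev's inequality. So \eqref{eq:mixture} gives
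\[
\E[y\,\varphi_F(U^\top x+s)]\ge\E[yf(x)]-O(k/K).
\]

\emph{Rounding.} Apply part (a) to $U$ and $V$, and then fix the best values of $x'$ and $Z_1,\dots,Z_k$. We obtain $s'\in\R^k$ with
\[
\E\bigl[y\,F\bigl(\sqw(V_1\cdot x+s'_1),\dots,\sqw(V_k\cdot x+s'_k)\bigr)\bigr]\ge\E[yf(x)]-O(k/K).
\]
The function $a\mapsto\sqw(a+s'_i)$ has at most one jump in $(-P/4,P/4)$. Since $\|V_i\|\le2$, the value $V_i\cdot x$ lies outside this interval with probability $O(1/P^2)$. So $\sqw(V_i\cdot x+s_i')$ agrees with a member of $\mathcal H(V_i)$ on all but an $O(1/K)$ fraction of $S$. Step 6 therefore finds a function with error at most $\opt(S)+O(k/K)\le\opt(S)+\eps$.

\paragraph{Completeness.}
The tests do not use the labels. An affine change of the input only changes the result of Step 1 by an orthogonal map. So we may assume that the log-concave distribution $\cD$ is isotropic, provided we verify Step 4 for all vectors $v$ with $\frac12\le\|v\|\le2$.

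Take an $L^2(\cD)$-orthonormal basis of the polynomials of degree at most $p$. By Fact~\ref{fact:lc}(ii), its empirical Gram matrix $\widehat G$ satisfies $\E\fr{\widehat G-I}^2\le(d+1)^{2p}C^{4p}/n$. So with probability at least $1-\delta/2$,
\[
\tfrac12\E_\cD Q^2\le\E_SQ^2\le2\E_\cD Q^2\qquad\text{whenever }\deg Q\le p.
\]
The same inequalities then hold for variances. In particular, the empirical covariance $\widehat\Sigma$ lies between $I/2$ and $2I$. By Fact~\ref{fact:lc}(i),
\[
\Var_S(Q)\le2C_{\mathrm{KLS}}\E_\cD\|\nabla Q\|^2\le4C_{\mathrm{KLS}}\E_S\|\nabla Q\|^2\le\sigma^2\,\E_S\|\widehat\Sigma^{1/2}\nabla Q\|^2.
\]
The last norm is that of the gradient in the new coordinates. So Steps 1 and 2 do not reject.

In the original coordinates, each function tested in Step 4 has the form $\psi^{\mathrm{slab}}(v'\cdot x+s')$, with $8^{-1/2}\le\|v'\|\le8^{1/2}$ and $s'\in[0,2\pi]$. By Fact~\ref{fact:lc}(iii), the density of $v'\cdot x$ under $\cD$ is unimodal and at most $\sqrt8$. Its reduction modulo $2\pi$ is therefore at most $2\sqrt8+1/(2\pi)<6$. Hence $\E_\cD\,\psi^{\mathrm{slab}}(v'\cdot x+s')\le12\pi/K\le40/K$.

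The function $\psi^{\mathrm{slab}}$ is $K$-Lipschitz. By symmetrization and the contraction inequality for Rademacher averages, the supremum of $|\E_S-\E_\cD|$ over all these functions has expectation $O(K\sqrt{d/n})$. It is thus at most $10/K$ with probability at least $1-\delta/2$, and then Step 4 does not reject.
\end{proof}

\begin{remark}
Fact~\ref{fact:lc}(i) comes from a recent preprint. It enters only through the value of $\sigma$ needed for completeness. Klartag's earlier bound of $O(\log d)$ on the Poincar\'e constant \cite{Kla23} allows $\sigma^2=O(\log d)$. With that bound alone, Theorem~\ref{thm:reg} gives all our results with running time $2^{\poly(k,\,\log d,\,1/\eps)}\poly(1/\delta)$.
\end{remark}

\subsection{Agnostic, Testable and TDS Learning}

Let $n$ be the sample size in Theorem~\ref{thm:erm}(b). The class $\cC$ induces at most $2^{2^k}(n+1)^{k(d+1)}$ labelings of $n$ points. By the VC inequality, for any labeled distribution, the empirical and true errors of all $f\in\cC$ differ by at most $\eps$ with probability at least $1-\delta$. In both proofs below we rescale $\eps$ and $\delta$ by constants at the end.

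\begin{proof}[Proof of Theorem~\ref{thm:agnostic}]
Run Algorithm~\ref{alg:erm} on $n$ samples. Except with probability $2\delta$, any output has error at most $\opt(\cD)+3\eps$. Completeness is Theorem~\ref{thm:erm}(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tds}]
Run Algorithm~\ref{alg:erm} on $n$ training samples to obtain $h$. Define a labeled distribution $\mathcal M$ as follows. With probability $1/2$, draw $x$ from the training marginal and label it $h(x)$. Otherwise draw $x$ from the test marginal and label it $-h(x)$. For every $f$,
\begin{equation}\label{eq:pool}
\err(f;\mathcal M)=\tfrac12+\tfrac12\bigl(\pr_{\Dtr}[f\ne h]-\pr_{\Dte}[f\ne h]\bigr).
\end{equation}
Run Algorithm~\ref{alg:erm} again, on $n$ fresh samples from $\mathcal M$. Reject if either run rejects, or if the second output has empirical error below $1/2-\eps$. Otherwise output $h$. The statements below hold except with probability $O(\delta)$.

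\paragraph{Soundness.}
Suppose we accept. Then every $f\in\cC$ has empirical error at least $1/2-2\eps$ on the second sample, and so $\err(f;\mathcal M)\ge1/2-3\eps$. By \eqref{eq:pool}, $\pr_{\Dte}[f\ne h]\le\pr_{\Dtr}[f\ne h]+6\eps$. The triangle inequality now gives
\[
\err(h;\Dte)\le\err(f;\Dte)+\err(f;\Dtr)+\err(h;\Dtr)+6\eps.
\]
Take the infimum over $f$, and use $\err(h;\Dtr)\le\opt(\Dtr)+3\eps$.

\paragraph{Completeness.}
Suppose the two marginals are equal and log-concave. Then $\mathcal M$ has the same marginal, so neither run rejects. By \eqref{eq:pool}, every $f\in\cC$ has error exactly $1/2$ under $\mathcal M$, and hence empirical error at least $1/2-\eps$.
\end{proof}

\end{document}
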